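\documentclass{amsart}
\usepackage[all]{xy}
\usepackage{amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
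\newcommand{\too}{\longrightarrow}
\newcommand{\op}{\mathrm{op}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\KMM}{KMM}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\TP}{TP}
\DeclareMathOperator{\LC}{LC}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Secondary $K$-theory at height two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To\"en and Vezzosi proposed secondary $K$-theory as an algebraic counterpart of elliptic cohomology. We confirm this expectation for motivic secondary $K$-theory in $p$-adic formal geometry, by computing it at chromatic height two, the highest height at which it can be nonzero. For $\Spf\cO_{\bbC_p}$ the answer is the elliptic cohomology theory $K(ku)$ of Baas--Dundas--Rognes. More generally, the \'etale secondary $K$-theory of a proper variety is the $K(ku)$-cohomology of its complex points. For the formal spectrum of the ring of integers of a $p$-adic field $F$, the answer is the $K$-theory of the motives of separable $F$-algebras. This follows from an equivalence between $K(1)$-local noncommutative motives over $\Spf\cO_F$ and Galois representations on $p$-adic $KU$-modules.
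\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $k$ be a commutative ring. A dg category over $k$ is \emph{smooth} if its diagonal bimodule is perfect, and \emph{proper} if its complexes of morphisms are perfect over $k$. As usual, we also require such categories to have a generator. Examples are the dg Azumaya algebras and the categories of perfect complexes on smooth proper $k$-schemes. To\"en's \emph{secondary Grothendieck ring} $K_0^{(2)}(k)$ is generated by the Morita classes of smooth proper dg categories, with one relation for each short exact sequence.

The motives of these categories generate Kontsevich's stable $\infty$-category $\KMM(k)$ of \emph{noncommutative mixed motives}; see \S\ref{sec:background}. Following Hoyois--Scherotzke--Sibilla \cite{HSS}, the (motivic) \emph{secondary $K$-theory} of $k$ is the ring spectrum
\[
K^{(2)}(k):=K(\KMM(k))\,.
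\]
There is a ring homomorphism $K_0^{(2)}(k)\to\pi_0K^{(2)}(k)$. The endomorphism spectrum of the unit motive is $K(k)$, so there is also a canonical map from iterated $K$-theory:
\begin{equation}\label{eq:iterated}
K(K(k))\too K^{(2)}(k)\,.
\end{equation}

Tabuada \cite{TabI,TabII} proved that the Brauer group of a field embeds in its secondary Grothendieck ring. The question behind such results is what kind of cohomology theory secondary $K$-theory is. To\"en and Vezzosi \cite{TV} designed it as an algebraic analogue of the theory of $2$-vector bundles of Baas--Dundas--Rognes. That theory is represented by $K(ku)$ and is a form of elliptic cohomology \cite{BDR,BDRR}. One categorical level lower, the corresponding analogy is made precise by two theorems. Suslin \cite{Suslin} identified the $p$-adic $K$-theory of a geometric point with that of a topological point. Thomason \cite{Thomason} identified the $K(1)$-local $K$-theory of a variety with its topological $K$-theory. The obstacle to secondary versions is that smooth proper dg categories are not classified, even over a point, and their motives are not known to come from varieties.

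We prove secondary versions of these theorems for $p$-adic formal bases. Fix a prime $p$. Let $K(1)$ denote Morava $K$-theory, and let $T(n)$ denote the telescope of a $v_n$-self map of a finite complex of type $n$. Given a $p$-complete $p$-torsion-free ring $R$, put
\begin{equation}\label{eq:formal}
\KMM(\Spf R):=\lim_n\KMM(R/p^n)\,,\qquad K^{(2)}(\Spf R):=K(\KMM(\Spf R))\,.
\end{equation}
Every smooth proper dg category over the formal scheme $\Spf R$, algebraizable or not, has a motive in $\KMM(\Spf R)$. The results below also hold, with the same proofs, for the thick subcategory generated by these motives.

Secondary $K$-theory is $T(n)$-acyclic for $n\geq3$, by fact (a) of \S\ref{sec:background}. Its highest chromatic layer is therefore its $T(2)$-localization, and this is what we compute. The first part treats geometric points and varieties, and the second part treats $p$-adic fields.

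\subsection*{First part}
Let $C=\bbC_p$, and fix an isomorphism of fields $C\simeq\bbC$. Write
\[
\bbE:=L_{T(2)}K(ku)\,.
\]
Let $X$ be a proper $C$-scheme. The strictly totally disconnected perfectoid spaces \cite[\S7]{Diamonds} over the rigid space $X^{\an}$ form a basis of its v-topology. We define the \emph{\'etale secondary $K$-theory} of $X$ by descent from this basis, with the usual bound on cardinalities:
\[
K^{(2)}_{\et}(X):=\lim_{\Spa(R,R^+)\to X^{\an}}L_{T(2)}K^{(2)}(\Spf R^+)\,.
\]

\begin{theorem}\label{thm:first}
\begin{itemize}
\item[(i)] The composition
\[
K(K(\cO_C))\too K^{(2)}(\cO_C)\too K^{(2)}(\Spf\cO_C)
\]
is a $T(2)$-equivalence. Consequently, $L_{T(2)}K^{(2)}(\Spf\cO_C)\simeq\bbE$.
\item[(ii)] For every proper $C$-scheme $X$, there is a natural equivalence
\[
K^{(2)}_{\et}(X)\simeq\bbE^{X(\bbC)}\,.
\]
\end{itemize}
\end{theorem}

For $p\geq5$, let $V(1)=\mathbb S/(p,v_1)$. Ausoni \cite[Thm.~1.1]{Ausoni} computed the $V(1)$-homotopy of $K(ku)$, and so we obtain explicit groups:

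\begin{corollary}\label{cor:rank}
For $p\geq5$, the graded group $v_2^{-1}V(1)_\ast K^{(2)}(\Spf\cO_C)$ is a free $\bbF_p[b^{\pm1}]$-module of rank $4p+4$. Here $b$ has degree $2p+2$ and satisfies $b^{p-1}=-v_2$.
\end{corollary}

\begin{remark}[Brauer classes]
The map from the derived Brauer group studied in \cite{TabII} is induced by a map defined on the space of Azumaya algebras. The universal cover of the neutral component of that space is $B^2k^\times$. For $k=\cO_C$, the resulting map $B^2\mu_{p^\infty}\to\Omega^\infty\bbE$ is the $p$-adic form of $K(\bbZ,3)\to BGL_1(ku)\to\Omega^\infty K(ku)$, from which $b$ is constructed in \cite{Ausoni}. Thus gerbes provide the periodicity of secondary $K$-theory, as line bundles provide Bott periodicity.
\end{remark}

\begin{corollary}\label{cor:classes}
Let $\mathcal X$ be a proper $\cO_C$-scheme with generic fiber $X$. Every sheaf of smooth proper dg categories on $\mathcal X$ has a class in the elliptic cohomology of $X(\bbC)$. These classes define a natural homomorphism $K_0^{(2)}(\mathcal X)\to\bbE^0(X(\bbC))$.
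\end{corollary}
\begin{proof}
Since $\mathcal X$ is proper, each map $\Spa(R,R^+)\to X^{\an}$ extends uniquely to $\Spf R^+\to\mathcal X$. A sheaf of smooth proper dg categories therefore defines an object of $\lim\KMM(\Spf R^+)$, and short exact sequences define cofiber sequences. Now apply Theorem \ref{thm:first}(ii).
\end{proof}

\begin{example}[Curves]
If $X$ is a smooth projective curve of genus $g$, then $K^{(2)}_{\et}(X)\simeq\bbE\oplus(\Sigma^{-1}\bbE)^{\oplus2g}\oplus\Sigma^{-2}\bbE$.
\end{example}

\subsection*{Second part}
Let $F\subset C$ be a finite extension of $\bbQ_p$, and let $\cK$ be the \'etale sheaf $L\mapsto L_{K(1)}K(L)$ on $\Spec F$. Its $p$-completed stalk is $KU_p$, with the Galois group acting through the cyclotomic character. The $p$-complete $\cK$-modules may thus be regarded as continuous semilinear Galois representations on $KU_p$-modules. Write $\Mod(\cK)^\wedge_p$ for their category, and $\Rep(F)$ for the subcategory of dualizable objects. Finally, let $\KMM_{\mathrm{sep}}(F)\subset\KMM(F)$ be the thick subcategory generated by the separable $F$-algebras; its additive version is studied in \cite{TVdB}.

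\begin{theorem}\label{thm:second}
\begin{itemize}
\item[(i)] There is a symmetric monoidal equivalence
\[
L_{K(1)}\Ind(\KMM(\Spf\cO_F))\simeq\Mod(\cK)^\wedge_p\,.
\]
\item[(ii)] There are equivalences of ring spectra
\[
L_{T(2)}K^{(2)}(\Spf\cO_F)\simeq L_{T(2)}K(\Rep(F))\simeq L_{T(2)}K(\KMM_{\mathrm{sep}}(F))\,.
\]
\end{itemize}
\end{theorem}

In item (i), the motives have good reduction, while the Galois representations may be arbitrarily ramified. Item (ii) says that, at height two, the secondary $K$-theory of $\Spf\bbZ_p$ is determined by the zero-dimensional objects over $\bbQ_p$.

\begin{corollary}\label{cor:split}
The spectrum $\bbE$ is a direct summand of $L_{T(2)}K^{(2)}(\cO_C)$. The spectrum $L_{T(2)}K(\Rep(F))$ is a direct summand of $L_{T(2)}K^{(2)}(\cO_F)$.
\end{corollary}

\begin{corollary}\label{cor:notiterated}
In contrast with Theorem \ref{thm:first}(i), the map from $K(K(\cO_F))$ to $K^{(2)}(\Spf\cO_F)$ is not a $T(2)$-equivalence.
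\end{corollary}

\begin{remark}[Previous results]
The map \eqref{eq:iterated} is discussed in \cite{TV,HSS}. We know of no earlier computation of the height two part of secondary $K$-theory over a base where it is nonzero.

The K\"unneth formula for $\TP$ of smooth proper dg categories over a perfect field is due to Blumberg--Mandell; see \cite{AMN}. The idea that $K(1)$-local $K$-theory and $\TC$ serve as the $p$-adic \'etale cohomology of such categories is due to Petrov--Vologodsky \cite{PV}, Scholze and Matsumoto. We refer to \cite{Matsumoto}, where the resulting Galois representations are shown to be de Rham. Step II of \S\ref{sec:first} follows that idea, with a finiteness argument in the spirit of \cite{Rigid}. Steps I and II of \S\ref{sec:first} are auxiliary. We prove them in the form needed here and claim no priority for them.
\end{remark}

\begin{remark}[Scope]
The theorems concern formal spectra and the motivic form of secondary $K$-theory. For the schemes $\Spec\cO_C$ and $\Spec\cO_F$ we obtain only Corollary \ref{cor:split}. Over $\cO_C$, the complementary summand would vanish if $K(1)$-local algebraic $K$-theory satisfied the K\"unneth formula for smooth proper dg categories. This is a $p$-adic form of Blanc's lattice conjecture \cite{Blanc}, which we do not prove. We also do not compute To\"en's ring $K_0^{(2)}$ itself.
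\end{remark}

\section{Background on noncommutative motives}\label{sec:background}

We identify dg categories up to Morita equivalence with small idempotent complete $k$-linear stable $\infty$-categories. Tensor products are derived, except between abelian groups. $K$-theory is nonconnective, and $\THH$, $\TC^-$, $\TP$, $\TC$ are $p$-completed and defined as in \cite{NS}. A spectrum is \emph{$m$-connective} if its homotopy vanishes in degrees $<m$. Localizing invariants are not required to preserve filtered colimits. Such an invariant $E$ is \emph{truncating} if $E(B)\simeq E(\pi_0B)$ for every connective ring spectrum $B$.

Let $U$ be the universal localizing invariant of $k$-linear categories that preserves filtered colimits \cite{BGT,HSS}. It is symmetric monoidal. By definition, $\KMM(k)$ is the thick subcategory of its target generated by the objects $U(\cA)$ with $\cA$ smooth and proper. This category is rigid, and
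\[
\map(U(\cA),U(\cB))\simeq K(\cA^{\op}\otimes_k\cB)\,.
\]
The limit $\KMM(\Spf R)$ is then rigid as well. We write its objects as $M=(M_n)_n$.

We use the following known results.
\begin{itemize}
\item[(a)] \emph{Purity} \cite{LMMT,CMNN2}. For $n\geq2$, a $T(n-1)\oplus T(n)$-equivalence of ring spectra induces a $T(n)$-equivalence on $K$-theory. In particular, $K(\bbZ)$-modules are $T(n)$-acyclic for $n\geq2$. Recall also that $T(1)$ and $K(1)$ have the same acyclic spectra.
\item[(b)] \emph{Excision} \cite{LT}. Let $B=B_1\times_{B_{12}}B_2$ be a pullback of $\mathrm E_1$-algebras over $k$. There is a $k$-algebra $Q$, with underlying module $B_1\otimes_BB_2$, through which the maps $B_i\to B_{12}$ factor. Every localizing invariant of $k$-linear categories sends the square formed by $B,B_1,B_2,Q$ to a pullback.
\item[(c)] \emph{Trace methods.} The invariant $K^{\mathrm{inv}}:=\fib(K^\wedge_p\to\TC)$ is truncating \cite{DGM}. The functor $\TC/p$ preserves colimits of connective cyclotomic spectra \cite{CMM}.
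\item[(d)] \emph{Generic fibers} \cite{BCM}. For every ring $B$, we have $L_{K(1)}K(B)\simeq L_{K(1)}K(B[1/p])$. If $B$ is commutative and $p$-complete, the trace identifies these spectra with $L_{K(1)}\TC(B)$.
\item[(e)] \emph{Descent} \cite{CMNN1}. Localizing invariants of $k$-linear categories with values in $K(1)$-local spectra satisfy \v Cech descent along finite locally free faithfully flat maps of commutative $k$-algebras.
\end{itemize}

Call an exact functor $\Phi\colon\cC\to\cD$ between small stable $\infty$-categories a \emph{$K(1)$-local Morita equivalence} if it satisfies the following two conditions. It induces $K(1)$-equivalences on mapping spectra, and for every $d\in\cD$ the object $d/p$ lies in the thick subcategory $\cD_0$ generated by the image of $\Phi$.

\begin{lemma}\label{lem:purity}
Assume that the mapping spectra of $\cC$ and $\cD$ are $K(\bbZ)$-modules. Then a $K(1)$-local Morita equivalence induces a $T(2)$-equivalence $K(\cC)\to K(\cD)$.
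\end{lemma}
\begin{proof}
For every $c\in\cC$, the map $\End(c)\to\End(\Phi c)$ is a $T(1)\oplus T(2)$-equivalence. Apply (a) and take the filtered colimit over the thick subcategories generated by one object. This shows that $K(\cC)\to K(\cD_0)$ is a $T(2)$-equivalence. In $\cD/\cD_0$ the prime $p$ is invertible, so the same argument shows that $K(\cD/\cD_0)$ is $T(2)$-acyclic. The localization sequence finishes the proof.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $R$ be $p$-complete and $p$-torsion-free. Then base change gives an equivalence $\perf(\THH(R))\simeq\lim_n\perf(\THH(R/p^n))$.
\end{lemma}
\begin{proof}
Write $B=\THH(R)$ and $B_n=\THH(R/p^n)$. The fibers of the maps $R\to R/p^n$ form a tower which is pro-zero modulo $p$. The same then holds for each term of the cyclic bar construction. By connectivity it holds for each homotopy group of $\fib(B\to B_n)/p$. Hence $B\simeq\lim_nB_n$, and the functor is fully faithful.

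Let $P=(P_n)$ be an object of the limit. The kernel of $\pi_0B_n\to\pi_0B_1$ is nilpotent, so all the $P_n$ have Tor-amplitude in one interval, which we may take to be $[0,a]$. The maps $\pi_0P_{n+1}\to\pi_0P_n$ are surjective. We can therefore choose a map $(B_n^{\oplus r})_n\to P$ which is surjective on $\pi_0$ for $n=1$, and hence for all $n$. Let $P'$ be its fiber.

If $a>0$, then $P'$ has amplitude in $[0,a-1]$. If $a=0$, the spectra $\map(P_n,\Sigma P_n')$ are $1$-connective and their transition maps are surjective on $\pi_1$. So the boundary map $P\to\Sigma P'$ vanishes, and $P$ is a retract of $(B_n^{\oplus r})_n$. By induction on $a$, the unit generates the limit as a thick subcategory.
\end{proof}

\begin{notation}
The functor $\THH$ is symmetric monoidal from $\KMM(R/p^n)$ to the cyclotomic $\THH(R/p^n)$-modules whose underlying module is perfect. For $M\in\KMM(\Spf R)$, put
\[
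X_R(M):=\lim_n\THH(M_n)\,,\qquad H_R(M):=L_{K(1)}\TC(X_R(M))\,.
\]
The tower is uniformly bounded below, so its limit in cyclotomic spectra is computed on underlying spectra. By Lemma \ref{lem:limit}, the module $X_R(M)$ is perfect over $\THH(R)$, and $X_R$ is symmetric monoidal and compatible with base change. Thus $H_R$ is exact and lax symmetric monoidal. Given a map $R\to R'$ of such rings, we write $H_{R'}(M)$ for the value of $H_{R'}$ on the base change of $M$.
\end{notation}

Suppose that $R'$ is the $p$-completion of a filtered colimit of $p$-complete $p$-torsion-free $R$-algebras $R_i$. Since the $X_{R_i}(M)$ are uniformly bounded below, fact (c) gives
\begin{equation}\label{eq:continuity}
\colim_iH_{R_i}(M)/p\simeq H_{R'}(M)/p\,.
\end{equation}

\section{Proof of Theorem \ref{thm:first}}\label{sec:first}

In the first step we show that $H_R$ computes the $K(1)$-local mapping spectra of $\KMM(\Spf R)$. In the second step we prove a K\"unneth formula for $H_R$ at geometric points. In the third step we pass to $K$-theory.

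\subsection*{Step I}
A smooth proper dg algebra need not be connective, so fact (c) does not apply to it directly. The following result removes this difficulty.

\begin{proposition}\label{prop:nil}
Let $E$ be a truncating invariant and $\cA$ a smooth proper dg category over $k$. For every nilpotent ideal $\mathfrak a\subset k$, we have $E(\cA)\simeq E(\cA\otimes_kk/\mathfrak a)$.
\end{proposition}

We first treat highly connective ideals. Unadorned tensor products are over $k$.

\begin{lemma}\label{lem:high}
There is an integer $c$ with the following property. For every map $B\to B'$ of connective $\mathrm E_1$-algebras over $k$ whose fiber $I$ is $c$-connective, we have $E(\cA\otimes B)\simeq E(\cA\otimes B')$.
\end{lemma}
\begin{proof}
We begin by presenting $\cA$ in terms of connective algebras. Let $\tau_{\geq0}\cA$ be the dg category obtained from the stable category $\cA$ by taking connective covers of its mapping complexes. Its modules are the additive functors from $\cA^{\op}$ to spectra. Among them, $\Ind(\cA)$ consists of the exact functors. These form the right orthogonal of a set of compact objects, namely the total cofibers of the squares of representable modules given by the pushout squares of $\cA$. By the localization theorem of Thomason and Neeman, $\cA$ is the idempotent completed quotient of $\perf(\tau_{\geq0}\cA)$ by these total cofibers.

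Choosing finitely many objects and finitely many squares, we write $\cA$ as a filtered colimit of idempotent completed quotients $\cA'=\perf(D)/\cN$. Here $D$ is a connective $k$-algebra and $\cN$ is a thick subcategory. The category $\cA$ is dualizable, hence compact, among $k$-linear categories. So one of the functors $r\colon\cA'\to\cA$ has a section. Taking endomorphisms of the images of $D$ gives algebra maps
\[
D\too A'\too A\,,\qquad\text{with}\quad\cA'=\perf(A')\quad\text{and}\quad\cA=\perf(A)\,.
\]
As $A$ is perfect over $k$, we can choose $c$ so that $A\otimes I$ is $1$-connective whenever $I$ is $c$-connective. Consider the pullback squares of algebras
\begin{equation}\label{eq:squares}
\vcenter{\xymatrix{
T'\ar[r]\ar[d]&A'\otimes B\ar[d]&T\ar[r]\ar[d]&A\otimes B\ar[d]\\
D\otimes B'\ar[r]&A'\otimes B'&D\otimes B'\ar[r]&A\otimes B'\,.
}}
\end{equation}
The left square maps to the right one.

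We claim that $E$ sends the left square to a pullback. Let $N$ be a $D$-module in the localizing subcategory generated by $\cN$. Then $N\otimes_DA'=0$. The fiber of $T'\to D\otimes B'$ is $A'\otimes I$, so
\begin{equation}\label{eq:same}
N\otimes_DT'\simeq N\otimes B'\,.
\end{equation}
This applies in particular to $N=\fib(D\to A')$. Hence the fiber of $T'\to A'\otimes B$, which is $\fib(D\to A')\otimes B'$, lies in the localizing subcategory generated by $\cN\otimes_DT'$. Moreover, $A'\otimes B$ is right orthogonal to that subcategory. It follows that $\perf(A'\otimes B)$ is the idempotent completed quotient of $\perf(T')$ by $\cN\otimes_DT'$. Likewise, $\perf(A'\otimes B')$ is the quotient of $\perf(D\otimes B')$ by $\cN\otimes B'$. For $N_1,N_2\in\cN$, equation \eqref{eq:same} gives
\begin{align*}
\map_{T'}(N_1\otimes_DT',N_2\otimes_DT')&\simeq\map_D(N_1,N_2\otimes B')\\
&\simeq\map_{D\otimes B'}(N_1\otimes B',N_2\otimes B')\,.
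\end{align*}
So the two quotient functors have equivalent kernels. This proves the claim.

Put $\Phi(-)=\fib(E(-\otimes B)\to E(-\otimes B'))$. By the claim, $\Phi(r)\colon\Phi(\cA')\to\Phi(\cA)$ factors through the fiber of $E(T)\to E(D\otimes B')$. Now $D\otimes B'$ is connective, and $T\to D\otimes B'$ has the $1$-connective fiber $A\otimes I$. Since $E$ is truncating, $\Phi(r)$ is zero. It also has a section, and so $\Phi(\cA)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nil}]
Write $E'=E(\cA\otimes-)$. For $m\geq0$, let $(\ast_m)$ be the assertion that $E'$ inverts every map of connective $k$-algebras which is an equivalence on $\tau_{\leq m}$. By Lemma \ref{lem:high}, it holds for large $m$.

Assume $(\ast_m)$, and let $B=B'\times_{B'\oplus\Sigma I}B'$ be a square-zero extension of a connective algebra $B'$ by an $m$-connective bimodule $I$. Let $Q$ be the algebra provided by (b). The map $B'\to Q$ has the $(m+1)$-connective cofiber $\Sigma I\otimes_BB'$. Its retraction $Q\to B'\oplus\Sigma I\to B'$ is therefore an equivalence on $\tau_{\leq m}$. So $E'$ inverts $B'\to Q$, and by (b) it inverts $B\to B'$.

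For $m\geq1$, this applies to the extensions $\tau_{\leq m}B\to\tau_{\leq m-1}B$; see \cite[\S7.4.1]{HA}. Thus $(\ast_m)$ implies $(\ast_{m-1})$, and $(\ast_0)$ holds. The case $m=0$ now shows that $E'$ inverts square-zero extensions of discrete $k$-algebras. The map $k\to k/\mathfrak a$ is a finite composition of these.
\end{proof}

\begin{corollary}\label{cor:trace}
Let $R$ be $p$-complete and $p$-torsion-free. For $M,N\in\KMM(\Spf R)$, the trace induces an equivalence $L_{K(1)}\map(M,N)\simeq H_R(M^\vee\otimes N)$.
\end{corollary}
\begin{proof}
By duality we may assume that $M=\one$. The fiber of the map $\map(\one,N)^\wedge_p\to\TC(X_R(N))$ is $\lim_nK^{\mathrm{inv}}(N_n)$. Proposition \ref{prop:nil} extends from the objects $U(\cA)$ to the thick subcategory which they generate. So this limit is $K^{\mathrm{inv}}(N_1)$. The latter is a module over $K(\bbF_p)^\wedge_p=H\bbZ_p$, and is therefore $K(1)$-acyclic.
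\end{proof}

\subsection*{Step II}
Recall that $K(\cO_C)^\wedge_p\simeq K(C)^\wedge_p\simeq ku_p$; see \cite{Suslin,Niziol}. Let $\beta$ be the Bott element. For modules over this ring spectrum, $K(1)$-localization is given by $(-)[1/\beta]^\wedge_p$.

\begin{proposition}\label{prop:Kunneth}
Let $V$ be a $p$-complete valuation ring containing $\cO_C$, with algebraically closed fraction field. Then $KU_p\simeq L_{K(1)}K(\cO_C)\simeq H_V(\one)$, and $H_V$ is a symmetric monoidal functor $\KMM(\Spf V)\to\perf(KU_p)$.
\end{proposition}

We first fix some notation. The ring $V$ is perfectoid. Its tilt $V^\flat$ is a valuation ring, complete with respect to a pseudouniformizer $\varpi$ such that $V^\flat/\varpi\simeq V/p$. The field $\kappa=V^\flat[1/\varpi]$ is algebraically closed. Put $A=W(V^\flat)$, and write $\varpi$ also for its Teichm\"uller lift. Let $\xi$ generate the kernel of $A\to V$. Modulo $p$, it is a unit multiple of $\varpi$. By \cite[\S6]{BMS}, we have
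\[
\pi_\ast\THH(V)=V[u]\,,\quad\pi_\ast\TC^-(V)=A[u,v]/(uv-\xi)\,,\quad\pi_\ast\TP(V)=A[\sigma^{\pm1}]\,,
\]
with $|u|=|\sigma|=2$ and $|v|=-2$. The canonical map is $A$-linear and sends $u$ to $\xi\sigma$. The cyclotomic Frobenius $\varphi$ is the Witt vector Frobenius on $A$ and sends $u$ to $\sigma$. The trace sends $\beta$ to $au$, where $a\in A$ reduces to a pseudouniformizer of $V^\flat$; see \cite{Hesselholt} and \cite[\S2]{BCM}.

Write $P=\TP(V)$ and $Y(M)=\TP(X_V(M))$.

\begin{lemma}\label{lem:TP}
For $M,N\in\KMM(\Spf V)$, the $\kappa$-vector spaces $\pi_i(Y(M)/p)[1/\varpi]$ are finite dimensional. Moreover, $Y(M)\otimes_PY(N)\to Y(M\otimes N)$ is an equivalence modulo $p$.
\end{lemma}
\begin{proof}
Put $X=X_V(M)$ and $Y=Y(M)$. The class $u$ defines an $S^1$-equivariant self-map of $X$. Since $X$ is bounded below, the maps $X\to X/u^n$ become arbitrarily connective. So $X^{hS^1}$ and $X_{hS^1}$ are $u$-complete, and $Y$ is $(p,\xi)$-complete.

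The quotient $X/u=X\otimes_{\THH(V)}V$ is a perfect complex of $V$-modules with an $S^1$-action. Its homotopy groups are finitely presented, and hence perfect, because $V$ is a valuation ring. By its Postnikov filtration, $X/u$ lies in the thick subcategory generated by $V$ with the trivial action. We have $Y/\xi=((X/u)^{tS^1})^\wedge_p$. It follows that the K\"unneth map is an equivalence modulo $(p,\xi)$, and that $Y/(p,\xi)$ lies in the thick subcategory generated by $P/(p,\xi)$. Coherent $A$-modules are closed under kernels, cokernels and extensions, and $V^\flat/\varpi$ is coherent. Therefore the homotopy groups of $Y/(p,\xi)$ are coherent $A$-modules.

Since $P$ is even and $p$ is a nonzerodivisor, $p$ acts as zero on $P/p$. Hence $W=\pi_i(Y/p)$ is a derived $\varpi$-complete $V^\flat$-module. The quotient $W/\varpi$ embeds in the $p$-torsion of $\pi_i(Y/(p,\xi))$, which is a finitely generated $V^\flat$-module.

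Put $t=\varpi^{1/p}$. Every ideal $\mathfrak a\subset V^\flat$ contains an element $x$ with $t\mathfrak a\subset(x)$: choose $x$ of nearly maximal absolute value. By induction on the number of generators, every submodule of a finitely generated $V^\flat$-module contains a finitely generated submodule with quotient killed by $t$; at each stage of the induction one uses a sufficiently high root of $t$. So there is a finitely generated $W_0\subset W$ with $tW\subset W_0+\varpi W$. The module $t(W/W_0)$ is derived complete and is divisible by $\varpi/t$. By the derived Nakayama lemma it is zero, that is, $tW\subset W_0$.

The module $W_0$ is the sum of a finite free module and a module killed by a power of $\varpi$. Thus $W$ contains a finite free submodule whose quotient is killed by a power of $\varpi$. This proves the first assertion.

Choose such free submodules for $i=0,1$, and realize them by a map $G\to Y/p$, where $G$ is a finite sum of shifts of $P/p$. Let $Z$ be the cofiber. Its homotopy groups are $V^\flat$-modules killed by a fixed power of $\varpi$, and so have flat dimension at most $2$ over $A$. By the Tor spectral sequence, a power of $\varpi$ kills $\pi_\ast(Z\otimes_PY(N))$. Thus both $Z\otimes_PY(N)$ and $G\otimes_PY(N)$ are $\xi$-complete, and so is $(Y\otimes_PY(N))/p$. The K\"unneth map modulo $p$ is now a map of $\xi$-complete modules which is an equivalence modulo $\xi$. Hence it is an equivalence.
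\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Kunneth}]
Define lax symmetric monoidal functors
\[
D(M):=Y(M)[1/\varpi]^\wedge_p\,,\qquad D^-(M):=\TC^-(X_V(M))[1/\varpi]^\wedge_p\,.
\]
We have $\pi_\ast D(\one)=W(\kappa)[\sigma^{\pm1}]$. By Lemma \ref{lem:TP}, the groups $\pi_iD(M)$ are finitely generated over the complete discrete valuation ring $W(\kappa)$, and $D$ is a symmetric monoidal functor to $\perf(D(\one))$.

The canonical map $D^-(M)\to D(M)$ is an equivalence. Indeed, $v$ acts locally nilpotently on the bounded below spectrum $X_V(M)_{hS^1}/p$, and hence so does $\xi=uv$. Since $\varphi(\varpi)=\varpi^p$, the Frobenius also induces a map $D^-(M)\to D(M)$. We obtain a monoidal natural endomorphism $\psi=\varphi\circ\mathrm{can}^{-1}$ of $D$, which is an automorphism on $D(\one)$. Its linearization is a monoidal transformation between symmetric monoidal functors on a rigid category, and so is invertible. Therefore $\psi$ is a Frobenius-semilinear bijection of each $\pi_iD(M)$.

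Modulo $p$, inverting $\beta=au$ in a $\TC^-(V)$-module is the same as inverting $\varpi$. The formula $\TC=\fib(\varphi-\mathrm{can})$ of \cite{NS} thus gives
\[
H_V(M)\simeq\fib(\psi-1\colon D(M)\to D(M))\,.
\]
We now apply Lang's theorem over the algebraically closed field $\kappa$. It shows that $\psi-1$ is surjective on $\pi_iD(M)$, that its kernel $\pi_iH_V(M)$ is a finitely generated $\bbZ_p$-module, and that
\[
\pi_iH_V(M)\otimes_{\bbZ_p}W(\kappa)\simeq\pi_iD(M)\,.
\]
For $M=\one$, this gives $\pi_\ast H_V(\one)=\bbZ_p[\beta^{\pm1}]$, which is the first assertion. In general, it shows that $H_V(M)$ is a perfect $KU_p$-module and that $H_V(M)\otimes_{KU_p}D(\one)\simeq D(M)$. The map $KU_p\to D(\one)$ is faithfully flat and $D$ is symmetric monoidal. Hence so is $H_V$.
\end{proof}

\subsection*{Step III}
Let $\Spa(R,R^+)$ be a strictly totally disconnected perfectoid space over $C$, and let $S$ be its profinite set of connected components. Each clopen subset $S'\subset S$ defines a direct factor $R^+_{S'}$ of $R^+$. For $s\in S$, the $p$-completion $V_s$ of $\colim_{S'\ni s}R^+_{S'}$ is a valuation ring as in Proposition \ref{prop:Kunneth}; see \cite[\S7]{Diamonds}. Write $\LC(S,-)$ for locally constant functions, that is, for the colimit of $(-)^{S_i}$ over the finite quotients $S_i$ of $S$. Consider the maps
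\begin{gather*}
\LC(S,K(\cO_C))=K(\LC(S,\cO_C))\too H_{R^+}(\one)\,,\\
H_{R^+}(M)\otimes_{H_{R^+}(\one)}H_{R^+}(N)\too H_{R^+}(M\otimes N)\,.
\end{gather*}
Both are defined for each clopen subset of $S$, compatibly with disjoint unions. After applying $L_{K(1)}(-)/p$, their stalks are equivalences, by \eqref{eq:continuity} and Proposition \ref{prop:Kunneth}. Since $S$ is compact, both maps are $K(1)$-equivalences.

Let $\cD$ be the category of dualizable objects among the $p$-complete $H_{R^+}(\one)$-modules. We have obtained symmetric monoidal functors
\[
\perf(\LC(S,K(\cO_C)))\too\KMM(\Spf R^+)\xrightarrow{\,H_{R^+}\,}\cD\,.
\]
The composition induces $K(1)$-equivalences on mapping spectra, and so does $H_{R^+}$, by Corollary \ref{cor:trace}. For $d\in\cD$, the module $d/p$ is compact, so it lies in the thick subcategory generated by the unit. Thus $H_{R^+}$ and the composition are both $K(1)$-local Morita equivalences. By Lemma \ref{lem:purity}, the first functor induces a $T(2)$-equivalence
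\begin{equation}\label{eq:local}
\LC(S,K(K(\cO_C)))\too K^{(2)}(\Spf R^+)\,,
\end{equation}
which is natural in $\Spa(R,R^+)$. By (a), the maps $K(\cO_C)\to KU_p\leftarrow ku$ identify $L_{T(2)}K(K(\cO_C))$ with $\bbE$. The case $R^+=\cO_C$ is item (i).

We turn to item (ii). For a spectrum $Z$, put $\Gamma(Z)=\lim\LC(S,Z)$, where the limit is the one defining $K^{(2)}_{\et}(X)$. Constant torsion sheaves have no higher cohomology on strictly totally disconnected spaces, and their v-cohomology agrees with their \'etale cohomology \cite[\S\S14--15]{Diamonds}. Suppose that the homotopy groups of $Z$ are $p$-power torsion. Since $\LC(S,-)$ commutes with Postnikov limits, we get
\[
\Gamma(Z)\simeq\lim_mR\Gamma(X^{\an}_{\et},\tau_{\leq m}Z)\simeq\lim_mR\Gamma(X_{\et},\tau_{\leq m}Z)\simeq Z^{X(\bbC)}\,,
\]
naturally in $Z$. The last two equivalences are the comparison theorems of Huber \cite[\S3.7]{Huber} and Artin for the proper scheme $X$ with torsion coefficients.

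Finally, $L_{T(2)}Z\simeq\lim_j(L_2^fZ\otimes F_j)$ for a suitable tower $(F_j)$ of finite complexes of type $2$. The functors $L_2^f(-)\otimes F_j$ commute with $\LC(S,-)$ and invert $T(2)$-equivalences. So \eqref{eq:local} gives
\[
K^{(2)}_{\et}(X)\simeq\lim_j\Gamma(\bbE\otimes F_j)\simeq\lim_j(\bbE\otimes F_j)^{X(\bbC)}\simeq\bbE^{X(\bbC)}\,.
\]
This completes the proof of Theorem \ref{thm:first}.

\section{Proof of Theorem \ref{thm:second}}

In the first step we construct a realization functor. In the second step we show that its image generates. In the third step we deduce the theorem and its corollaries.

We use the following results of Thomason \cite{Thomason} and Clausen--Mathew \cite{CM}, which apply because $F$ has finite cohomological dimension. Every $\cK$-module $\cF$ is hypercomplete, and taking sections commutes with colimits of $\cK$-modules. For each finite extension $L/F$, there is a convergent spectral sequence
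\begin{equation}\label{eq:ss}
H^s(\mathrm{Gal}(\overline F/L),\pi_t\cF_{\overline F})\Longrightarrow\pi_{t-s}\cF(L)\,.
\end{equation}

\subsection*{Step I}
By an \emph{order} we mean a finite flat commutative $\cO_F$-algebra $B$ such that $B[1/p]$ is \'etale over $F$. For a finite \'etale $F$-algebra $L$, let $\cO_L$ be its maximal order. Put $\cC_B:=L_{K(1)}\Ind(\KMM(\Spf B))$. By Corollary \ref{cor:trace}, the mapping spectrum in $\cC_B$ between motives $M$ and $N$ is $H_B(M^\vee\otimes N)$.

\begin{lemma}\label{lem:potential}
For every $M\in\KMM(\Spf\cO_F)$, there is a finite extension $L/F$ such that the image of $M/p$ in $\cC_{\cO_L}$ lies in the thick subcategory generated by the unit.
\end{lemma}
\begin{proof}
Put $N=M/p$, and consider the map
\[
H_B(N^\vee)\otimes_{H_B(\one)}H_B(N)\too H_B(N^\vee\otimes N)\,.
\]
For $B=\cO_C$ it is an equivalence, by Proposition \ref{prop:Kunneth}. By \eqref{eq:continuity}, the identity of $N$ lies in its image on $\pi_0$ already for $B=\cO_L$, with $L/F$ finite. This map is obtained by applying $\map(N,-)$ to the counit $H_B(N)\otimes_{H_B(\one)}\one\to N$ in $\cC_B$. So the counit has a section. Its source is a filtered colimit of objects of the thick subcategory generated by $\one$. Since $N$ is compact in $\cC_B$, it is a retract of one of them.
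\end{proof}

\begin{proposition}\label{prop:realization}
The formula $\cH(M)(L):=H_{\cO_L}(M)$ defines a symmetric monoidal exact functor $\cH\colon\KMM(\Spf\cO_F)\to\Rep(F)$. It induces $K(1)$-localization on mapping spectra.
\end{proposition}
\begin{proof}
The functor $B\mapsto H_B(M)$ on orders is the restriction of the localizing invariant
\[
\cB\longmapsto L_{K(1)}\TC\big(X_{\cO_F}(M)\otimes_{\THH(\cO_F)}\THH(\cB)\big)\,.
\]
By (e), it satisfies finite flat descent.

We claim that it inverts every map of orders $B\to B'$ with $B[1/p]\simeq B'[1/p]$. It suffices to prove this for $M/p$. Choose $L$ as in Lemma \ref{lem:potential}. On orders over $\cO_L$, the functor $B\mapsto H_B(M/p)$ lies in the thick subcategory generated by the functor $B\mapsto H_B(\one)$. By (d), the latter is $L_{K(1)}K(B[1/p])$. This proves the claim for orders over $\cO_L$. The general case follows by descent along $B\to B\otimes_{\cO_F}\cO_L$ and $B'\to B'\otimes_{\cO_F}\cO_L$.

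A covering $L_1\to L_2$ of finite \'etale $F$-algebras induces a finite faithfully flat map $\cO_{L_1}\to\cO_{L_2}$. By the claim, we may replace the terms of its \v Cech nerve by their normalizations. Hence $\cH(M)$ is an \'etale sheaf. It is a $p$-complete module over $\cH(\one)\simeq\cK$.

By Lemma \ref{lem:potential}, the map $\cH(M)\otimes_\cK\cH(N)\to\cH(M\otimes N)$ is \'etale locally an equivalence modulo $p$. So $\cH$ is a symmetric monoidal functor to $\Mod(\cK)^\wedge_p$, and its values are dualizable. Finally, $\map(\cH(M),\cH(N))=H_{\cO_F}(M^\vee\otimes N)$, and Corollary \ref{cor:trace} gives the last assertion.
\end{proof}

By \eqref{eq:continuity}, the $p$-completed stalk of $\cH(M)$ is $H_{\cO_C}(M)$. For schemes, it can be identified as follows.

\begin{lemma}\label{lem:geometric}
For a smooth projective $\cO_C$-scheme $Y$, the natural maps
\[
L_{K(1)}K(Y_C)\longleftarrow L_{K(1)}K(Y)\too H_{\cO_C}(U(Y))
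\]
are equivalences.
\end{lemma}
\begin{proof}
The left map is an equivalence by (d) and Zariski descent. By Thomason's theorem, its target is $KU_p^{Y(\bbC)}$, which satisfies the K\"unneth formula. So $L_{K(1)}K$ is symmetric monoidal on the rigid thick subcategory of $\KMM(\cO_C)$ generated by the smooth projective schemes. By Proposition \ref{prop:Kunneth}, the right map is a monoidal transformation between symmetric monoidal functors on this category. It is therefore invertible.
\end{proof}

\subsection*{Step II}
A ramified extension of $F$ does not have good reduction, so it is not evident that its permutation representation can be reached from $\KMM(\Spf\cO_F)$. We reach it through the torsion of abelian schemes.

\begin{proposition}\label{prop:generation}
Let $\cF$ be a $\cK$-module with $\cF[1/p]=0$. Assume that $\cH(U(Y))\otimes_\cK\cF$ has no global sections for every smooth projective $\cO_F$-scheme $Y$. Then $\cF=0$.
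\end{proposition}
\begin{proof}
Let $I\subset\mathrm{Gal}(\overline F/F)$ be the inertia group. Call a discrete $I$-module \emph{acyclic} if all its cohomology groups, including $H^0$, vanish.

Let $F'/F$ be a finite unramified extension and $Y$ a smooth projective $\cO_{F'}$-scheme. For every finite unramified $F''/F'$, the scheme $Y_{\cO_{F''}}$ is smooth and projective over $\cO_F$. Its realization over $F$ is the direct image of its realization over $F''$. Let $\cG$ be the tensor product over $\Spec F'$ of $\cF$ with the realization of $Y$. By the hypothesis and the projection formula, $\cG(F'')=0$ for all such $F''$.

Take the colimit of the spectral sequences \eqref{eq:ss} for $\cG$ over these fields. The group $I$ has $p$-cohomological dimension $1$, so the colimit degenerates. Using Lemma \ref{lem:geometric}, we conclude that
\begin{equation}\label{eq:acyclic}
\pi_t\big(L_{K(1)}K(Y_C)\otimes_{KU_p}\cF_{\overline F}\big)\quad\text{is acyclic for every }t\,,
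\end{equation}
where $Y_C$ is the base change along $\cO_{F'}\subset C$.

Let $A$ be a projective abelian scheme over $\cO_{F'}$, and write $H^1(A)$ for $H^1_{\et}(A_C,\bbZ_p)$. The Hopf algebra $\pi_\ast L_{K(1)}K(A_C)$ is the $p$-adic topological $K$-theory of a torus. It is therefore an exterior algebra over $\pi_\ast KU_p$ on its primitive elements of degree $1$. The edge map of Thomason's spectral sequence sends these isomorphically onto $H^1(A)(1)$. So $H^1(A)(1)$ is a Galois equivariant direct summand of $\pi_1L_{K(1)}K(A_C)$.

Fix $t$ and put $W=\pi_t\cF_{\overline F}$. Apply \eqref{eq:acyclic} to a product of projective abelian schemes $A_1,\dots,A_r$ over $\cO_{F'}$. Their $K$-theories are free, and the Tate twists are absorbed by the isomorphism $\pi_{t+2}\cF_{\overline F}\simeq W(1)$. We find that
\begin{equation}\label{eq:acyclic2}
H^1(A_1)\otimes_{\bbZ_p}\cdots\otimes_{\bbZ_p}H^1(A_r)\otimes_{\bbZ_p}W\quad\text{is acyclic.}
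\end{equation}

Suppose that $W\neq0$. It is a discrete $p$-power torsion module, so $W[p]$ contains an irreducible $\bbF_p$-representation $\rho$ of $I$. Wild inertia is a normal pro-$p$ subgroup, and so acts trivially on $\rho$. Hence $\rho$ factors through the tame quotient $I\to\bbF_q^\times$, where $\bbF_q$ is the residue field of some finite unramified extension $F'/F$.

Let $\pi$ be a uniformizer of $F'$, and let $G$ be the $\pi$-torsion of a Lubin--Tate formal group over $\cO_{F'}$. This is a finite flat group scheme, and $I$ acts on $Q=G(\overline F)$ through a faithful representation of $\bbF_q^\times$. That group has order prime to $p$, so $\rho$ is a direct summand of $Q^{\otimes r}$ for some $r\geq1$. Consequently,
\begin{equation}\label{eq:nonzero}
H^0(I,(Q^\vee)^{\otimes r}\otimes_{\bbF_p}W[p])\neq0\,.
\end{equation}

By Raynaud's theorem \cite[Thm.~3.1.1]{BBM}, a finite flat commutative group scheme over a local ring is the kernel of an isogeny $A\to A'$ of projective abelian schemes. For $G$, this gives an exact sequence of Galois modules
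\[
0\too H^1(A')\too H^1(A)\too Q^\vee\too0\,.
\]
Let $Z$ be the complex $H^1(A')\to H^1(A)$, placed in homological degrees $1$ and $0$. By \eqref{eq:acyclic2}, all terms of $Z^{\otimes r}\otimes W$ are acyclic, so its $I$-hypercohomology vanishes. On the other hand, its top homology group is
\[
H_r(Z^{\otimes r}\otimes W)=(Q^\vee)^{\otimes r}\otimes_{\bbF_p}W[p]\,.
\]
The invariants of this group form the lowest hypercohomology group, which contradicts \eqref{eq:nonzero}. Thus all the groups $\pi_t\cF_{\overline F}$ vanish. Since $\cF$ is hypercomplete, it is zero.
\end{proof}

\subsection*{Step III}
For $d\in\Rep(F)$, the object $d/p$ is dualizable in $\Mod(\cK)$, and hence compact. The motives $U(Y)$ of smooth projective schemes are self-dual. So Proposition \ref{prop:generation} says that the objects $\cH(U(Y))/p$ are compact generators of the category of $p$-power torsion $\cK$-modules. That category is equivalent to $\Mod(\cK)^\wedge_p$ by $p$-completion.

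The colimit-preserving extension $\cC_{\cO_F}\to\Mod(\cK)^\wedge_p$ of $\cH$ therefore sends the compact generators $M/p$ to a set of compact generators. It is fully faithful on them by Proposition \ref{prop:realization}. Hence it is an equivalence, which proves item (i).

It also follows that every $d/p$ lies in the thick subcategory generated by the objects $\cH(U(Y))$. Thus $\cH$ is a $K(1)$-local Morita equivalence, and Lemma \ref{lem:purity} gives the first equivalence of item (ii).

For the second equivalence, send $M\in\KMM_{\mathrm{sep}}(F)$ to the presheaf $L\mapsto L_{K(1)}K(M\otimes_FL)$, which is a sheaf by (e). A separable algebra becomes Morita equivalent to a product of copies of the base field after a finite extension. So this defines a symmetric monoidal functor to $\Rep(F)$, which induces $K(1)$-localization on mapping spectra. The image of $U(L)$ corepresents sections over $L$, so these objects generate. The functor is therefore a $K(1)$-local Morita equivalence, and Lemma \ref{lem:purity} completes the proof of Theorem \ref{thm:second}.

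\begin{proof}[Proof of Corollary \ref{cor:split}]
The first assertion follows from Theorem \ref{thm:first}(i). For the second, let $\cB\subset\KMM(\cO_F)$ be the thick subcategory generated by the smooth projective schemes $Y$. By (d) and (e), the presheaf $L\mapsto L_{K(1)}K(Y_{\cO_L})$ is a $p$-complete $\cK$-module. Its map to $\cH(U(Y))$ is an equivalence on $p$-completed stalks by Lemma \ref{lem:geometric}, and hence is an equivalence. Together with Proposition \ref{prop:generation}, this shows that $\cB\to\Rep(F)$ is a $K(1)$-local Morita equivalence. So the composition $K(\cB)\to K^{(2)}(\cO_F)\to K(\Rep(F))$ is a $T(2)$-equivalence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:notiterated}]
Choose a prime $\ell$ not dividing $p(p-1)$. Choose a closed subgroup $\Delta\simeq\bbZ_\ell$ of $\mathrm{Gal}(\overline F/F)$ which maps isomorphically onto the unramified $\bbZ_\ell$-quotient, and let $F_\infty$ be its fixed field. The open subgroups of $\Delta$ have no higher $p$-primary cohomology and act trivially on $\bbZ_p(1)$. So every finite extension of $F_\infty$ has $K(1)$-local $K$-theory $KU_p$.

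Consider the two exact functors $\KMM_{\mathrm{sep}}(F)\to\perf(KU_p)$ given by $L_{K(1)}K(-\otimes_FF_\infty)$ and $L_{K(1)}K(-\otimes_FC)$. They agree on the thick subcategory generated by the unit. They send the unramified extension $F'$ of degree $\ell$ to $KU_p$ and to $KU_p^{\oplus\ell}$, respectively.

The integer $\ell-1$ is nonzero in $\pi_0\bbE$. Indeed, $\bbE\neq0$ by \cite{Yuan}, and a nonzero $T(2)$-local $\mathrm E_\infty$-ring is rationally nonzero by \cite{MNN}. Hence, under Theorem \ref{thm:second}(ii), the class of $F'$ does not come from $\pi_0L_{T(2)}K(K(\cO_F))$.
\end{proof}

\end{document}
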